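\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title[Collapse of codimension one]{Failure of the curvature-dimension characterization for collapse of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

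\begin{abstract}
Which smooth weighted $n$-manifolds are limits of $N$-manifolds with $\Ric\geq K$? For $N\geq n+2$ the answer is known to be the condition $\CD(K,N)$, while the case $N=n+1$ was left out of the theorems of Lott and Lott--Villani. In this paper, we show that this answer is false for $N=n+1$, for any $n\geq 2$ and any $K\in\R$: the limit satisfies an additional curvature inequality. The inequality is sharp for surfaces, and we give a construction showing that it is asymptotically sharp as $n\to\infty$. For instance, a closed Einstein $n$-manifold with $\Ric=n-1$ and $n\geq3$ is a limit of $(n+1)$-manifolds with $\Ric\geq K$ if $K\leq n-2$, and is not such a limit if $K>n-2+\frac1n$.
\end{abstract}

\maketitle

\section{Introduction}

Describing the spaces to which manifolds can collapse under a lower Ricci curvature bound is a basic problem in Riemannian geometry. Since the work of Fukaya \cite{F} and Cheeger and Colding \cite{CC2}, the limit is considered together with the limit of the renormalized volume measures. Lott and Villani \cite{LV} and Sturm \cite{St} showed that a limit of $N$-manifolds with $\Ric\geq K$ satisfies the curvature-dimension condition $\CD(K,N)$. For a smooth closed weighted manifold $(B^n,g,\psi\vol_g)$ and $q=N-n>0$, this is the Bakry--\'Emery inequality
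\begin{align}
\Ric_N:=\Ric-q\,\frac{\Hess \psi^{1/q}}{\psi^{1/q}}\geq Kg. \label{be}
\end{align}

When $q\geq 2$ is an integer, Lott \cite[Theorem 3]{L} proved the converse (cf. \cite[Section 7]{LV}): every closed weighted manifold satisfying \eqref{be} is a limit of $N$-manifolds with $\Ric\geq K$. One takes a warped product with a small $S^q$, whose own curvature takes care of the fiber directions. A circle has no curvature, and to our knowledge the case $q=1$ has remained undecided. The failure of the warped product does not decide it, since a collapsing sequence need not consist of fiber bundles, by Anderson \cite{An}. For more discussions on the flexibility of collapse, see for example \cite{HNW,Z}. Some singular $\RCD(K,N)$ spaces are known not to be limits of $N$-manifolds, such as the cone over $\R P^2$ for $N=3$ (an observation of De Philippis, Mondino and Topping based on \cite{Si}), but there the space is non-collapsed and the obstruction is topological.

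We will prove a necessary condition and a sufficient condition for $q=1$, and deduce that the converse fails. All manifolds are connected and without boundary, volume measures are renormalized, and $R$ denotes the scalar curvature. We begin with the necessary condition.

\begin{Thm}\label{thm:obs}
Let $n\geq2$, and let $M_i^{n+1}$ be complete manifolds with $\Ric\geq K_i\to K$ which converge to $(X,d,m)$ in the pointed measured Gromov--Hausdorff sense. Suppose that an open set $\Omega\subseteq X$ is locally isometric to a smooth Riemannian $n$-manifold $(\Omega,g)$, and that $m=\psi\vol_g$ on $\Omega$ with $\psi$ positive and locally semiconcave. Then, in the sense of measures on $\Omega$,
\begin{align}
(n-1)R\,\psi-(2n-1)\Delta\psi\geq n^2K\psi. \label{main}
\end{align}
\end{Thm}

No upper curvature bound and no fibration are assumed. If $X$ is a closed smooth manifold, the assumption on $m$ holds automatically, see Proposition \ref{pro:han}.

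To compare \eqref{main} with \eqref{be}, suppose that $\psi$ is smooth and denote
\begin{align}
E=\Ric-\frac{\Hess\psi}{\psi}-Kg,\qquad D=\frac{\Delta\psi}{\psi}+K. \label{ED}
\end{align}
Then $\CD(K,n+1)$ says that $E\geq0$. The warped product with a circle has $\Ric\geq K$ exactly when $E\geq 0$ and $D\leq0$. The inequality \eqref{main} says that $D\leq\frac{n-1}{n}\tr E$. Our second result shows that a positive $D$ of almost this size does occur.

\begin{Thm}\label{thm:con}
Let $(B^n,g)$ be closed with $n\geq3$, let $\psi>0$ be smooth and let $K\in\R$. If
\begin{align}
E\geq0\qquad\text{and}\qquad (n-2)E\geq Dg, \label{suff}
\end{align}
then $(B,g,\psi\vol_g)$ is a measured Gromov--Hausdorff limit of closed $(n+1)$-manifolds with $\Ric\geq K_i\to K$. If $K\neq0$, one may take $K_i=K$.
\end{Thm}

Thus if $E=e\,g$ for a function $e\geq 0$, then $D\leq(n-1)e$ is necessary and $D\leq(n-2)e$ is sufficient. In particular we have the following.

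\begin{Cor}\label{cor:ein}
Let $K>0$.
\begin{itemize}
\item[(1)] Every closed $n$-manifold with $\Ric\geq n-1$, $n\geq3$, is a Gromov--Hausdorff limit of closed $(n+1)$-manifolds with $\Ric\geq n-2$.
\item[(2)] If a closed $n$-manifold with $\Ric=n-1$, $n\geq 2$, is a Gromov--Hausdorff limit of closed $(n+1)$-manifolds with $\Ric\geq K$, then $K\leq n-2+\frac1n$.
\item[(3)] A Riemannian $2$-sphere with its area measure is a measured Gromov--Hausdorff limit of closed $3$-manifolds with $\Ric\geq K$ if and only if its Gauss curvature is at least $2K$.
\end{itemize}
\end{Cor}

Finally we obtain counterexamples to the converse. They persist even if one allows an arbitrary loss in the curvature bound.

\begin{Thm}\label{thm:ex}
\begin{itemize}
\item[(1)] For each $n\geq2$ and $K,K'\in\R$, there is a round $n$-sphere with a smooth positive weight which satisfies $\Ric_{n+1}\geq K$, but is not a measured Gromov--Hausdorff limit of complete manifolds of dimension at most $n+1$ with $\Ric\geq K'$.
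\item[(2)] For each integer $N\geq4$, there is a collapsed $\RCD(0,N)$ space, smooth away from one point, which is not a pointed measured Gromov--Hausdorff limit of complete manifolds of dimension at most $N$ with any uniform lower Ricci bound.
\end{itemize}
\end{Thm}

\begin{Rem}
The closest earlier estimate that we know is due to Hu, Huang and Liu \cite[Lemma 2.2]{HHL}. They use $n$ functions on an $(n+1)$-manifold to bound the integral of the scalar curvature, with an unspecified constant, over the set where the Gram matrix is uniformly nondegenerate. For \eqref{main} we need an exact constant and an inequality which remains valid where the Gram matrix degenerates. Bochner formulas for the wedge product of harmonic differentials were used by Cheeger and Naber \cite{CN}. The surgery in Theorem \ref{thm:con}, which replaces neighborhoods of circle fibers by Schwarzschild-type metrics, goes back to Sha and Yang \cite{SY} and Anderson \cite{An}. Here it is performed at the critical density, where the surgeries together change the Ricci curvature by a definite amount.
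\end{Rem}

For $n\geq3$ we do not determine the exact threshold. For the unit sphere it lies in $[n-2,\,n-2+\frac1n]$, and finding it remains open.

\section{Warped products and harmonic charts}

Given $(B^n,g)$, a smooth $\psi>0$ and a constant $\tau>0$, consider $\bg=g+\tau^2\psi^2d\theta^2$ on $B\times S^1$, with unit vertical vector $e_0$. The mixed Ricci curvatures vanish, and
\begin{align}
\Ric_\bg|_{TB}=\Ric_g-\frac{\Hess\psi}{\psi},\qquad \Ric_\bg(e_0,e_0)=-\frac{\Delta\psi}{\psi}. \label{warp}
\end{align}
A function $u$ on $B$ is harmonic for $\bg$ if and only if $\dv(\psi\na u)=0$. We then call it $\psi$-harmonic.

For $n\geq3$ it is convenient to use Weyl's variables for static metrics. Put $k=n-2$, $U=\log\psi$ and $h=\psi^{2/k}g$, so that
\begin{align}
\bg=e^{-2U/k}h+\tau^2e^{2U}d\theta^2. \label{weyl}
\end{align}
By the formula for a conformal change, \eqref{warp} becomes
\begin{align}
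\Ric_\bg|_{TB}=\Ric_h-\frac{n-1}{k}\,dU\otimes dU+\frac{\Delta_hU}{k}\,h,\qquad \Ric_\bg(e_0,e_0)=-e^{2U/k}\Delta_hU. \label{weylric}
\end{align}
We will also change the whole $(n+1)$-dimensional metric conformally. Recall that
\begin{align}
\begin{split}
\Ric_{e^{2w}\bg}&=\Ric_\bg+\mathcal{L}_\bg w+(n-1)(dw\otimes dw-|dw|^2\bg),\\
\mathcal{L}_\bg w&:=-(n-1)\Hess_\bg w-(\Delta_\bg w)\bg.
\end{split}\label{conf}
\end{align}

We need two known results on limit spaces. The first concerns the limit measure.

\begin{Pro}(\cite{Ha})\label{pro:han}
Let $(B,g)$ be a closed Riemannian manifold and let $m$ be a finite measure of full support such that $(B,d_g,m)$ satisfies $\CD(K,\infty)$. Then $m=e^{-f}\vol_g$ with $f$ locally semiconvex.
\end{Pro}

In particular $\psi=e^{-f}$ is positive and locally semiconcave. Such a function is locally Lipschitz, and its Hessian is a Radon measure. The second result is the harmonic approximation theorem of Ambrosio and Honda.

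\begin{Pro}(\cite[Section 4]{AH})\label{pro:ah}
Let complete manifolds $(M_i,m_i,p_i)$ of a fixed dimension and with a uniform lower Ricci bound converge to $(X,d,m,p)$. Let $u=(u^1,\dots,u^n)$ be harmonic on $B_{4r}(p)$. Then along a subsequence there are harmonic maps $u_i:B_{3r}(p_i)\to\R^n$ converging to $u$ strongly in $H^{1,2}$. Moreover, $\la\na u_i^a,\na u_i^b\ra$ converges to $\la\na u^a,\na u^b\ra$ strongly in $L^1$ on $B_{2r}$.
\end{Pro}

By the Cheng--Yau gradient estimate \cite{CY}, the $u_i$ are uniformly Lipschitz on $B_{2r}(p_i)$ and converge uniformly there. By the Bochner formula and the cut-off functions of \cite{CC1},
\begin{align}
\sup_i\int_{B_{2r}(p_i)}|\Hess u_i|^2\,dm_i<\infty. \label{hess}
\end{align}

\section{A Bochner inequality in codimension one}

In this section $M$ is a Riemannian manifold of dimension $n+1\geq3$ and $u:M\to\R^n$ is harmonic. Latin indices run from $1$ to $n$ and Greek indices from $0$ to $n$. Denote
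\begin{align*}
G^{ab}=\la\na u^a,\na u^b\ra,\qquad W^{abc}=\Hess u^a(\na u^b,\na u^c),
\end{align*}
and let $\hat G$ be the cofactor matrix of $G$. Note that
\begin{align}
\begin{split}
\la\na G^{ab},\na u^c\ra&=W^{abc}+W^{bac},\\
2W^{abc}&=\la\na G^{ab},\na u^c\ra+\la\na G^{ac},\na u^b\ra-\la\na G^{bc},\na u^a\ra.
\end{split}\label{W}
\end{align}
Let $Z$ be the vector field dual to $*(du^1\wedge\dots\wedge du^n)$. It is defined locally and up to sign, and satisfies
\begin{align}
\dv Z=0,\quad du(Z)=0,\quad Z\otimes Z=(\det G)\,g^{-1}-\sum\hat G_{ab}\na u^a\otimes\na u^b. \label{Z}
\end{align}
Fix $\lambda\geq1$, put $\Lambda=\lambda^{n-1}$ and $A=\frac{n-1}{n}$, and consider the globally defined quantities
\begin{align*}
Y&=\frac A4\na(\Lambda\tr G+\det G)+\na_ZZ,\\
\mathcal{R}&=\frac A2\sum(\Lambda\delta_{ab}+\hat G_{ab})\Ric(\na u^a,\na u^b)+\Ric(Z,Z).
\end{align*}
If $\Ric\geq K$, then
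\begin{align}
\mathcal{R}\geq K\,T(G),\qquad T(G):=\frac A2(\Lambda\tr G+n\det G)+\det G. \label{T}
\end{align}
From \eqref{Z} and $\Delta u=0$ we have $\la\na_ZZ,\na u^a\ra=-\Hess u^a(Z,Z)=\sum\hat G_{bc}W^{abc}$. Together with \eqref{W} this gives
\begin{align}
\la Y,\na u^a\ra=y^a(G,W), \label{y}
\end{align}
where $y^a$ is a universal expression, polynomial in $G$ and linear in $W$.

\begin{Lem}\label{lem:boch}
At every point where $G\leq\lambda I$ we have $\dv Y\geq\mathcal{R}$. Moreover, for $0<G\leq\lambda I$ there is a universal nonnegative quadratic form $W\mapsto q(G;W)$, depending continuously on $G$, such that
\begin{align}
\dv Y\geq\mathcal{R}+q(G;W). \label{boch}
\end{align}
Equality holds in \eqref{boch} if $M$ is a warped product with a circle and $u$ is pulled back from the base.
\end{Lem}

\begin{proof}
Consider first a point where $G>0$. After a constant rotation of $\R^n$, there is an orthonormal basis $e_0,\dots,e_n$ at this point with $\na u^a=\sqrt{\gamma_a}\,e_a$ and $Z=Je_0$, where $J^2=\gamma_1\cdots\gamma_n$. Denote
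\begin{align*}
h^a=\gamma_a^{-1/2}\Hess u^a,\qquad \xi_\alpha=\sum_ah^a_{\alpha a},\qquad S=\frac14\sum_{\alpha,a,b}(h^a_{\alpha b}-h^b_{\alpha a})^2.
\end{align*}
Then $\na_\alpha G^{ab}=\sqrt{\gamma_a\gamma_b}\,(h^a_{\alpha b}+h^b_{\alpha a})$ and $\na_\alpha\log\det G=2\xi_\alpha$. Differentiating $|Z|^2=\det G$ and $du(Z)=0$, we get
\begin{align}
\na_\alpha Z=J\Big(\xi_\alpha e_0-\sum_ah^a_{\alpha0}e_a\Big). \label{dZ}
\end{align}
The Bochner formula gives
\begin{align*}
\tfrac14\Delta\tr G&=\tfrac12\sum_a\gamma_a(|h^a|^2+\Ric_{aa}),\\
\tfrac14\Delta\det G&=J^2\Big(\tfrac12\sum_a(|h^a|^2+\Ric_{aa})-\tfrac14\sum_{\alpha,a,b}(h^a_{\alpha b}+h^b_{\alpha a})^2+|\xi|^2\Big).
\end{align*}
Since $\dv Z=0$, we also have $\dv\na_ZZ=\Ric(Z,Z)+\tr(\na Z\circ\na Z)$. By \eqref{dZ},
\begin{align*}
\sum_a|h^a|^2-\tfrac14\sum_{\alpha,a,b}(h^a_{\alpha b}+h^b_{\alpha a})^2+|\xi|^2=J^{-2}|\na Z|^2+S.
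\end{align*}
Let $\na^+Z$ and $\na^-Z$ be the symmetric and skew-symmetric parts of $\na Z$. Adding up, we obtain
\begin{align}
\begin{split}
\dv Y-\mathcal{R}={}&\frac A2\sum_a(\Lambda\gamma_a-J^2)|h^a|^2+(1+A)|\na^+Z|^2\\
&+\frac1n\Big((n-1)J^2S-|\na^-Z|^2\Big).
\end{split}\label{Q}
\end{align}
The first term is nonnegative because $J^2\leq\lambda^{n-1}\gamma_a$. For the last term, \eqref{dZ} gives
\begin{align*}
J^{-2}|\na^-Z|^2=\frac14\sum_{a,b}(h^a_{0b}-h^b_{0a})^2+\frac12\sum_a(\xi_a+h^a_{00})^2.
\end{align*}
As $h^a$ is trace free, $\xi_a+h^a_{00}=\sum_{b\neq a}(h^b_{ba}-h^a_{bb})$, which is a sum of $n-1$ terms. On the other hand, keeping in $S$ only the terms with $\alpha\in\{0,a,b\}$,
\begin{align*}
S\geq\frac14\sum_{a,b}(h^a_{0b}-h^b_{0a})^2+\frac12\sum_a\sum_{b\neq a}(h^b_{ba}-h^a_{bb})^2.
\end{align*}
So $|\na^-Z|^2\leq(n-1)J^2S$ by the Cauchy--Schwarz inequality. This shows that the right side of \eqref{Q} is a nonnegative quadratic form on all $n$-tuples of trace free symmetric tensors.

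This form has no cross terms between the components $h^a_{0b}$ and the components $h^a_{bc},h^a_{00}$. Hence it does not increase if we set the $h^a_{0b}$ to zero. The remaining components are determined by $G$ and $W$, since $h^a_{00}=-\sum_bh^a_{bb}$, and we define $q(G;W)$ to be the resulting value. The right side of \eqref{Q} is a polynomial in $du$ and $\Hess u$, and evaluating it in the frame $G^{-1/2}\na u$ shows that $q$ is continuous in $G$. On a warped product with $u$ pulled back from the base, $h^a_{0b}=0$, so equality holds.

Finally consider the set $\{\det G=0\}$. In its interior $Z$ and $\det G$ vanish identically, so \eqref{Z} gives $\dv Y-\mathcal{R}=\frac{A\Lambda}{2}|\Hess u|^2\geq0$. More generally, $\dv Y-\mathcal{R}$ is given everywhere by the same polynomial in $du$ and $\Hess u$. Any linear map with $G\leq\lambda I$ is a limit of linear maps with $0<G\leq\lambda I$, so this polynomial is nonnegative at all degenerate points with $G\leq\lambda I$ as well.
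\end{proof}

\section{Proof of Theorem \ref{thm:obs}}

We pass to the limit in Lemma \ref{lem:boch}, and compare the result with the equality case on the warped product over $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Fix $\lambda\in(1,2)$, $p\in\Omega$ and points $p_i\to p$. Since $\psi$ is positive and locally Lipschitz, for small $r$ there are $\psi$-harmonic coordinates $u$ on a neighborhood of $\overline{B_{4r}(p)}$, of class $W^{2,s}$ for all $s<\infty$, whose Gram matrix satisfies $\lambda^{-1}I<G<\lambda I$. Thus $G$ is continuous and $W\in L^2$. Let $u_i$ be given by Proposition \ref{pro:ah}, with associated $G_i$, $W_i$, $Y_i$. On $B_{2r}(p_i)$ the $G_i$ are uniformly bounded, the $W_i$ are bounded in $L^2$ by \eqref{hess}, and
\begin{align}
\int_{B_{2r}(p_i)}|G_i-G\circ u^{-1}\circ u_i|^2\,dm_i\to0. \label{Gconv}
\end{align}

We claim that $G_i\leq\lambda I$ on $B_r(p_i)$ for large $i$. Choose $\lambda'<\lambda$ with $G\leq\lambda'I$. For a unit vector $v\in\R^n$, the function $f_i=(G_i(v,v)-\lambda')_+$ satisfies $\Delta f_i\geq-C$ weakly, by the Bochner formula. By \eqref{Gconv} it tends to zero in $L^2$, uniformly in $v$. Moser iteration on balls of radius $s<r$ gives $\sup_{B_r(p_i)}f_i\leq C(s)\|f_i\|_{L^2}+Cs^2$. Taking $s$ small and then $i$ large proves the claim.

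Let $\zeta\in C_c^1(u(B_r(p)))$. For large $i$, the function $\zeta(u_i)$ on $B_{2r}(p_i)$ has compact support in $B_r(p_i)$. As $u_i$ is harmonic,
\begin{align*}
\int\zeta(u_i)\la\na G_i^{ab},\na u_i^c\ra\,dm_i=-\sum_d\int G_i^{ab}G_i^{cd}\,\partial_d\zeta(u_i)\,dm_i,
\end{align*}
and the same identity holds for $u$ and $m$. So \eqref{W} and \eqref{Gconv} show that $\int\zeta(u_i)W_i\,dm_i\to\int\zeta(u)W\,dm$. Using the $L^2$ bound for $W_i$ and \eqref{Gconv} again, we get
\begin{align}
\int\zeta(u_i)P(G_i)W_i\,dm_i\to\int\zeta(u)P(G)W\,dm \label{Wconv}
\end{align}
for all $\zeta\in C_c(u(B_r(p)))$ and all continuous functions $P$.

Now let $\zeta\geq0$ be of class $C^1_c$. Take a continuous function $0\leq\chi\leq1$ on symmetric matrices which equals $1$ on $\{G\geq\lambda^{-1}I\}$ and is supported in $\{G\geq\frac14I\}$. From Lemma \ref{lem:boch}, \eqref{T} and \eqref{y},
\begin{align*}
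-\sum_a\int\partial_a\zeta(u_i)\,y^a(G_i,W_i)\,dm_i\geq\int\zeta(u_i)\big(K_iT(G_i)+\chi(G_i)q(G_i;W_i)\big)\,dm_i.
\end{align*}
Let $W_0$ be a continuous function on $\R^n$ with values in tensors of the same type as $W$. Since $q\geq0$, its polarization satisfies
\begin{align*}
q(G_i;W_i)\geq2q(G_i;W_i,W_0(u_i))-q(G_i;W_0(u_i)).
\end{align*}
We insert this, let $i\to\infty$ using \eqref{Gconv} and \eqref{Wconv}, and then let $W_0(u)\to W$ in $L^2$. The result is
\begin{align}
-\sum_a\int\partial_a\zeta(u)\,y^a(G,W)\,dm\geq\int\zeta(u)\big(KT(G)+q(G;W)\big)\,dm. \label{lim}
\end{align}

On the other hand, define a signed measure on $B_r(p)$ by
\begin{align*}
\nu=\frac A2\sum(\Lambda\delta_{ab}+\hat G_{ab})(\psi\Ric-\Hess\psi)(\na u^a,\na u^b)-(\det G)\Delta\psi.
\end{align*}
If $\psi$ is smooth, then \eqref{warp} and the equality case of Lemma \ref{lem:boch} give
\begin{align}
-\sum_a\int\partial_a\zeta(u)\,y^a(G,W)\,dm=\int\zeta(u)\,d\nu+\int\zeta(u)\,q(G;W)\,dm. \label{id}
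\end{align}
In general, mollify $\psi$ to get uniformly Lipschitz $\psi_j$ with $\psi_j\to\psi$ in every $W^{1,s}$, $s<\infty$, and $\Hess\psi_j\to\Hess\psi$ weakly as measures. The $\psi_j$-harmonic maps on $B_{3r}(p)$ with boundary value $u$ converge to $u$ in every $W^{2,s}_{loc}$, and hence in $C^1_{loc}$. So \eqref{id} holds for $\psi$ as well.

Comparing \eqref{lim} and \eqref{id}, we have $\nu\geq KT(G)\psi$ on $B_r(p)$. Note that $|G-I|+|\Lambda-1|\leq C(n)(\lambda-1)$, and that $T(I)=nA+1=n$ when $\Lambda=1$. Therefore
\begin{align*}
A(R\psi-\Delta\psi)-\Delta\psi-nK\psi\geq-C(n)(\lambda-1)\big(|\Hess\psi|+(|\Ric|+|K|)\psi\big)
\end{align*}
near $p$. Since $p$ is arbitrary, this holds on all of $\Omega$. Letting $\lambda\to1$ and multiplying by $n$ gives \eqref{main}.
\end{proof}

\section{Counterexamples for the converse}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
We may assume that the lower Ricci bound of the approximating manifolds is nonpositive. After taking products with small flat tori, we may also assume that they have the maximal allowed dimension.

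(1) Let $x$ be a coordinate function on the unit sphere $S^n\subset\R^{n+1}$, and let $\psi=n+1+(n-1)x$. Since $\Hess x=-xg$ and $x/\psi\geq-\frac12$,
\begin{align*}
\Ric_{n+1}=(n-1)\Big(1+\frac x\psi\Big)g\geq\frac{n-1}{2}\,g.
\end{align*}
At the point $x=-1$ we have $\Delta\psi/\psi=\frac12n(n-1)$, and so
\begin{align*}
(n-1)R-(2n-1)\frac{\Delta\psi}{\psi}=-\frac{n(n-1)}{2}.
\end{align*}
Rescale the sphere to have radius $\delta$. Then $\Ric_{n+1}\geq\frac{n-1}{2\delta^2}$, while Theorem \ref{thm:obs} forces $K'\leq-\frac{n-1}{2n\delta^2}$ for any approximating sequence. It suffices to take $\delta$ small.

(2) Let $n=N-1\geq3$, and consider the cone
\begin{align*}
g=dr^2+\frac{n-2}{n-1}\,r^2g_{S^{n-1}},\qquad\psi=r.
\end{align*}
Its link has $\Ric=n-1$ and diameter less than $\pi$, so it is an $\RCD(n-1,n)$ space. The measure on the cone is $r^ndr$ times the volume of the link. By Ketterer \cite{K}, such a cone is $\RCD(0,n+1)$. Away from the vertex, $R=\Delta\psi/\psi=(n-1)r^{-2}$. So \eqref{main} would read $-n(n-1)r^{-2}\geq n^2K$, which for any $K$ is false when $r$ is small.
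\end{proof}

\section{Construction of collapsing sequences}

In this section we prove Theorem \ref{thm:con} and Corollary \ref{cor:ein}. By \eqref{weylric}, lowering $\Delta_hU$ raises the Ricci curvature of the fiber, and lowers that of the base by only $\frac1{n-2}$ times as much. On a closed manifold this must be balanced by point sources, at which $U\to-\infty$. Each of these will be replaced by a Schwarzschild metric. We first record how to close up a horizon whose cone angle is too small.

\begin{Lem}\label{lem:cap}
Suppose that $dt^2+f(t)^2g_{S^{n-1}}+y(t)^2d\theta^2$ has $\Ric\geq K+1$ for $0<t<t_1$, where $f,y$ are smooth on $[0,t_1)$ and
\begin{align*}
f(0)>0,\quad f'(0)=0,\quad f''(0)>0,\qquad y(0)=0,\quad y'(0)=\alpha\in(0,1).
\end{align*}
For small $t_0$, the part $\{t<2t_0\}$ can be replaced by a smooth doubly warped metric on $D^2\times S^{n-1}$ with $\Ric>K$, in which the disc has diameter $O(t_0)$ and the spheres have radius $f(0)+O(t_0)$.
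\end{Lem}

\begin{proof}
The eigenvalues of the Ricci tensor are
\begin{align}
\begin{gathered}
-\frac{y''}{y}-(n-1)\frac{f''}{f},\qquad-\frac{y''}{y}-(n-1)\frac{f'y'}{fy},\\
-\frac1f\Big(f''+\frac{f'y'}{y}\Big)+(n-2)\frac{1-f'^2}{f^2}.
\end{gathered}\label{dw}
\end{align}
Letting $t\to0$ in the third one, we can choose $\beta>2f''(0)$ with $-\beta/f(0)+(n-2)/f(0)^2>K$. Then choose $\alpha'\in(\alpha,1)$ with $\beta\alpha/\alpha'>2f''(0)$, and $\kappa>|K|+(n-1)\beta/f(0)$.

Let $\tilde y$ solve $\tilde y''=-P\tilde y$ with $\tilde y(0)=0$ and $\tilde y'(0)=1$. Here $P$ is $\kappa$ plus a nonnegative bump, which is constant near $0$ and supported in $[0,t_0^2)$. We increase the height of the bump until $\tilde y'(t_0^2)=\alpha'$. Then $\tilde y$ is increasing and concave until it reaches the value $y(t_0)$, at a time $s=(\alpha/\alpha'+o(1))t_0$, and $\tilde y'(s)=\alpha'+o(1)>y'(t_0)$. Define $\tilde f$ on $[0,s]$ by
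\begin{align*}
\tilde f'(t)=\frac{\beta}{\tilde y(t)}\int_0^t\tilde y,\qquad\tilde f(s)=f(t_0).
\end{align*}
Near $0$ the function $\tilde y$ is odd and $\tilde f$ is even, so they define a smooth metric on $D^2\times S^{n-1}$. We have $\beta t/2\leq\tilde f'\leq\beta t$ and $0\leq\tilde y'/\tilde y\leq1/t$. Thus the two terms in $\tilde f''+\tilde f'\tilde y'/\tilde y=\beta$ both lie in $[0,\beta]$. By \eqref{dw}, this metric has $\Ric>K$ when $t_0$ is small. Also $\tilde f'(s)\geq\beta s/2>f'(t_0)$.

Attach this cap to $\{t\geq t_0\}$. Both warping functions have a strictly concave corner, which we round off as in Perelman \cite{P}. On a short interval around the corner, replace each function by its $C^1$ cubic interpolation. As the interval shrinks, the first derivatives stay bounded and both second derivatives tend to $-\infty$ uniformly, so \eqref{dw} exceeds $K$ there. Since \eqref{dw} is affine in the second derivatives, a final mollification preserves the strict inequality.
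\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:con}]
Put $k=n-2$, $U_0=\log\psi$ and $h=\psi^{2/k}g$. Fix $\ep>0$ and a smooth positive function $\rho$ with
\begin{align}
\max\{D,0\}<\rho\,\psi^{2/k}\leq\max\{D,0\}+\ep. \label{rho}
\end{align}
The construction uses three scales,
\begin{align*}
L\to0,\qquad\ell=L^{20n},\qquad b=L^8\ell.
\end{align*}
The constants $c,C>0$ and the terms $o(1)$ may depend on $g,\psi,\rho$, and the constants do not depend on $L$. All metrics have the form (metric on the base) $+\,\tau^2(\text{function})^2d\theta^2$, so their curvature does not depend on $\tau$, which will be chosen last. In Steps 1--3, distances and volumes on $B$ refer to $h$. Fix a smooth even function $0\leq\chi\leq1$ which equals $1$ on $[-1,1]$ and is supported in $(-2,2)$.\\

\textit{Step 1. Placing the sources.}

Take a maximal $4L$-separated set $\{q\}$ in $B$. The Voronoi cell $C_q$ lies between $B_{2L}(q)$ and $B_{4L}(q)$. On each sphere $\partial B_L(q)$ take a maximal $10\ell$-separated set, and divide the mass $\int_{C_q}\rho$ equally among its points. We obtain points $p_j$ with masses
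\begin{align*}
cL\ell^{n-1}\leq m_j\leq CL\ell^{n-1}.
\end{align*}
A ball of radius $s\in[\ell,30L]$ contains at most $C(s/\ell)^{n-1}$ of these points.

Let $\Gamma$ be the Green function of $(B,h)$, with $-\Delta_h\Gamma(\cdot,y)=\delta_y-\vol(B)^{-1}$, and denote
\begin{align*}
V=\int_B\Gamma(\cdot,y)\rho(y)\,dy-\sum_jm_j\Gamma(\cdot,p_j),\qquad V_j=V+m_j\Gamma(\cdot,p_j).
\end{align*}
Then $\Delta_hV=-\rho$ away from the $p_j$. We claim that
\begin{align}
\begin{split}
|V|+|dV|&\leq CL|\log L|\quad\text{outside }\textstyle\bigcup_jB_\ell(p_j),\\
|V_j|+|dV_j|&\leq CL|\log L|\quad\text{on }B_{5\ell}(p_j).
\end{split}\label{V}
\end{align}
Recall that $|\Gamma|\leq Cd^{2-n}$, $|\na\Gamma|\leq Cd^{1-n}$ and $|\na_x\na_y\Gamma|\leq Cd^{-n}$ at distance $d$. The total mass in each cell is zero. So a cell at distance $d\geq20L$ contributes at most $CL^{n+1}d^{-n}$, and these contributions sum to at most $CL|\log L|$. There are boundedly many other cells. In them the density $\rho$ contributes at most $CL$. The points at distance between $s$ and $2s$, for $s\geq\ell$, contribute at most $C(s/\ell)^{n-1}L\ell^{n-1}s^{1-n}=CL$, and there are $O(|\log L|)$ dyadic values of $s$. This proves \eqref{V}.

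Near $p_j$ we use normal coordinates $x$ for $h$, with $r=|x|$. We write $O_2(\sigma)$ for a quantity $f$ with $|f|+r|\partial f|+r^2|\partial^2f|\leq C\sigma$. Denote
\begin{align*}
\phi=\Big(\frac{a_j}{r}\Big)^k,\qquad a_j^k=\frac{m_j}{2k|S^{n-1}|},\qquad U=U_0+V,\qquad c_j=(U_0+V_j)(p_j).
\end{align*}
The expansion of the Green function at its pole gives $m_j\Gamma(\cdot,p_j)=2\phi+O_2(r\phi)$. On $B_{5\ell}(p_j)$ we have $\Delta_hV_j=-\rho+m_j/\vol(B)$, so \eqref{V} and the Schauder estimates give $|\partial^2V_j|\leq C/\ell$ on $B_{4\ell}(p_j)$. Hence on $b\leq r\leq4\ell$,
\begin{align}
\phi\leq CL^{-8n}r=o(1),\qquad U=c_j-2\phi+O_2(r),\qquad|dU|\leq CL^{-8n}. \label{U}
\end{align}
In particular $a_j/b\to0$.

Let $\bg_0$ be the metric \eqref{weyl} defined by $h$ and $U$. Outside the balls $B_\ell(p_j)$, it follows from \eqref{warp}, \eqref{weylric} and \eqref{V} that
\begin{align*}
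\Ric_{\bg_0}|_{TB}=Kg+E-\frac{\rho\,\psi^{2/k}}{k}\,g+o(1),\qquad\Ric_{\bg_0}(e_0,e_0)=K-D+\rho\,\psi^{2/k}+o(1).
\end{align*}
By \eqref{suff} and \eqref{rho}, we have $\Ric_{\bg_0}\geq K-\ep-o(1)$ there. On $b\leq r\leq4\ell$, \eqref{weylric} and \eqref{U} give $\Ric_{\bg_0}\geq-CL^{-16n}$.\\

\textit{Step 2. Concentrating curvature along the spheres.}

The points $p_j$ were placed on hypersurfaces because a large amount of Ricci curvature can be created there at a small cost. Near $\partial B_L(q)$ let $s=d(q,\cdot)-L$ and
\begin{align*}
w_1=-L^2\chi(4s/L)\sqrt{s^2+\ell^2},
\end{align*}
and extend $w_1$ by zero outside these disjoint shells. Then $|w_1|+|dw_1|\leq CL^2$, and since $|\Hess_hs|\leq C/L$,
\begin{align*}
\Hess_hw_1=-\sigma\,ds\otimes ds+O(L),\qquad\sigma=\frac{L^2\ell^2\chi(4s/L)}{(s^2+\ell^2)^{3/2}}\geq0.
\end{align*}
The Hessian with respect to $\bg_0$ differs from this by $O(|dU||dw_1|)$. Thus
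\begin{align*}
\mathcal{L}_{\bg_0}w_1\geq\big(c\sigma-CL-CL^2|dU|\big)\bg_0.
\end{align*}
On $B_{4\ell}(p_j)$ we have $\sigma\geq cL^2/\ell=cL^{2-20n}$, which dominates $L^{-16n}$. By \eqref{conf}, the metric $\bg_1=e^{2w_1}\bg_0$ satisfies
\begin{align}
\begin{split}
\Ric_{\bg_1}&\geq K-\ep-o(1)\quad\text{outside }\textstyle\bigcup_jB_\ell(p_j),\\
\Ric_{\bg_1}&\geq cL^2/\ell\quad\text{on }b\leq r\leq4\ell.
\end{split}\label{g1}
\end{align}

\textit{Step 3. Gluing in the Schwarzschild metrics.}

On $\{r>a_j\}\times S^1$ consider
\begin{align*}
\mathbf{s}_j=e^{2w_1(p_j)}\Big(e^{-2c_j/k}(1+\phi)^{4/k}dx^2+\tau^2e^{2c_j}\Big(\frac{1-\phi}{1+\phi}\Big)^2d\theta^2\Big).
\end{align*}
Put $z=r(1+\phi)^{2/k}$ and $F=1-4a_j^kz^{-k}$. Up to a constant factor in $[c,C]$ and a rescaling of $\theta$, this is the Ricci flat Riemannian Schwarzschild metric
\begin{align}
F^{-1}dz^2+z^2g_{S^{n-1}}+F\,d\theta^2. \label{schw}
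\end{align}
We compare $\mathbf{s}_j$ and $\bg_1$ on $b\leq r\leq2b$, in the coordinates $(x,\tau\theta)$. There $h=dx^2+O_2(b^2)$ and $w_1=w_1(p_j)+O_2(b)$. By \eqref{U}, the terms linear in $\phi$ agree, and $\phi^2\leq CL^{-16n}b^2\leq Cb$. Therefore $\bg_1-\mathbf{s}_j=O_2(b)$. Define $\bg_2$ to be $\bg_1$ outside the balls $B_{2b}(p_j)$, and
\begin{align*}
\bg_2=\chi(r/b)\,\mathbf{s}_j+(1-\chi(r/b))\,\bg_1\quad\text{on }a_j<r\leq2b.
\end{align*}
Then
\begin{align}
\Ric_{\bg_2}=0\quad\text{on }r\leq b,\qquad|\Ric_{\bg_2}|\leq C/b\quad\text{on }b\leq r\leq2b. \label{g2}
\end{align}

We remove this error by a second conformal change. For the metric \eqref{schw}, the eigenvalues of $2z^{3/2}\Hess\sqrt z$ in the radial, circle and sphere directions are
\begin{align*}
\frac{k(1-F)-F}{2},\qquad\frac{k(1-F)}{2},\qquad F.
\end{align*}
Each is at least $-F/2$, and the trace is $k(1-F)+(n-\frac32)F$. So the eigenvalues of $2z^{3/2}\mathcal{L}(-\sqrt z)$ are at least $k(1-F)+kF/2\geq k/2$. The case $F=1$ is the same estimate for $-\sqrt r$ on the flat product. On $b\leq r\leq4\ell$, by \eqref{U}, the metric $\bg_2$ is $o(1)$-close to a flat product in the scale invariant $C^1$ norm, and $z/r=1+O_2(\phi)$. It follows that
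\begin{align*}
\mathcal{L}_{\bg_2}(-\sqrt z)\geq c\,z^{-3/2}\,\bg_2\quad\text{on }a_j<r\leq4\ell.
\end{align*}
Now let $\bg_3=e^{2w_2}\bg_2$, where near each $p_j$
\begin{align*}
w_2=-L^3\chi(r/\ell)\sqrt{\ell z},
\end{align*}
and $w_2=0$ elsewhere. On $r\leq\ell$ the quadratic terms in \eqref{conf} are $O(L^6\ell/z)=o(L^3\ell^{1/2}z^{-3/2})$. So the Ricci tensor increases there by at least $cL^3\ell^{1/2}z^{-3/2}$. For $r\leq2b$ this is at least $cL^3\ell^{1/2}b^{-3/2}=c/(Lb)$, which dominates the error in \eqref{g2}. On $\ell\leq r\leq2\ell$ the Ricci tensor changes by $O(L^3/\ell)$, which is dominated by \eqref{g1}. For small $L$ we conclude that
\begin{align*}
\Ric_{\bg_3}\geq K+1\quad\text{on }a_j<r\leq2\ell,\qquad\Ric_{\bg_3}\geq K-2\ep\quad\text{everywhere}.
\end{align*}

\textit{Step 4. Closing up and passing to the limit.}

On $a_j<r\leq b$ the metric $\bg_3$ has the form $dt^2+f^2g_{S^{n-1}}+y^2d\theta^2$, where $t$ is the distance to the horizon $\{r=a_j\}$. In \eqref{schw}, $z$ is a smooth even function of the distance to the horizon with positive second derivative there, and $\sqrt F$ is a smooth odd function with positive first derivative. As $w_2$ is a smooth function of $z$ with $z|\partial_zw_2|=o(1)$, the functions $f$ and $y$ have the same properties. Moreover $y$ is proportional to $\tau$. Choose $\tau\leq b$ so small that $y'(0)<1$ for every $j$, and apply Lemma \ref{lem:cap} with $t_0\leq La_j$ sufficiently small. We obtain a closed smooth manifold $M_L^{n+1}$ with $\Ric\geq K-2\ep$.

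Let $\pi:M_L\to B$ be the projection, where each cap is projected to the sphere along which it is attached. By \eqref{V} and \eqref{U}, over the complement of the balls $B_b(p_j)$ the metric is $(1+o(1))$-bi-Lipschitz to $g+\tau^2\psi^2d\theta^2$. Inside these balls the base metric is at least $(1-o(1))g$, because $1+\phi\geq1$. So $\pi$ is $(1+o(1))$-Lipschitz as a map to $(B,g)$, and its image is $Cb$-dense. Conversely, the preimage of $\overline{B_b(p_j)}$ has diameter at most $Cb$, and the circles have length at most $C\tau$. Since the $p_j$ are $10\ell$-separated, a minimizing geodesic of $(B,g)$ meets at most $C/\ell$ of these balls. Going around them costs at most $Cb/\ell=CL^8$. This shows that $\pi$ is an $o(1)$-Gromov--Hausdorff approximation.

Over the complement of the balls, $\pi_*\vol=2\pi\tau(1+o(1))\psi\vol_g$. The rest of $M_L$ has volume at most $C\tau\sum_jb^n\leq C\tau(b/\ell)^n=o(\tau)$, if the caps are small enough. So the renormalized measures converge to a constant multiple of $\psi\vol_g$. Letting $L\to0$ and then $\ep\to0$, a diagonal sequence proves the theorem. If $K\neq0$, we rescale the metrics by factors tending to $1$ to get $K_i=K$.
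\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ein}]
For (1), apply Theorem \ref{thm:con} with $\psi=1$ and $K=n-2$, so that $E\geq g$ and $D=n-2$.

For (2), pass to a subsequence along which the renormalized measures converge. The limit measure has full support and satisfies $\CD(K,n+1)$, so Proposition \ref{pro:han} and Theorem \ref{thm:obs} apply. Integrating \eqref{main} gives $n(n-1)^2\geq n^2K$.

For (3), let $\kappa$ be the Gauss curvature. With $n=2$ and $\psi$ constant, \eqref{main} says that $\kappa\geq2K$. Conversely, take the circle bundle of Euler number $j$ with the metric $g+\tau^2\omega^2$. Here the connection form $\omega$ satisfies $\tau\,d\omega=\sqrt{2K}\,d\mathrm{vol}_g$, and $\tau=\sqrt{2K}\vol(S^2,g)/(2\pi j)$. By O'Neill's formulas its Ricci eigenvalues are $K,\kappa-K,\kappa-K$, and it converges to $(S^2,g)$ with its area measure as $j\to\infty$.
\end{proof}

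\begin{Rem}
The circle bundles used for surfaces are far from optimal in higher dimensions. If a Riemannian submersion with geodesic circle fibers has $\Ric\geq K$, then O'Neill's formulas give $R\geq(n+2)K$ on the base. Over an Einstein manifold with $\Ric=n-1$ this means $K\leq\frac{n(n-1)}{n+2}$, which is less than $n-2$ when $n\geq5$. So the inequality satisfied by such bundles does not extend to general collapse of codimension one.
\end{Rem}

\end{document}
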